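# Exponentially many embedded minimal surfaces of every large genus in the three-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large $g$, the round three-sphere contains at least $2^{g/6-3}$ pairwise non-congruent closed embedded minimal surfaces of genus $g$. The previous lower bounds were polynomial in $g$. The surfaces consist of three copies of a great sphere joined by small Costa–Hoffman–Meeks surfaces.

## 1. Introduction

Let $\mathcal S_g$ be the set of closed connected embedded minimal surfaces of genus $g$ in the round sphere $S^3\subset\mathbb R^4$, modulo $O(4)$. Lawson [La] proved that $\mathcal S_g$ is never empty. The following bounds are known for all large $g$.

- Ketover [Ke] proved that $|\mathcal S_g|\to\infty$. His argument gives $cg/\log\log g$ surfaces, all of area less than $4\pi^2$.
- Karpukhin, Kusner, McGrath and Stern [KKMS] found $\lfloor (g-1)/4\rfloor+1$ surfaces, all of area less than $8\pi$.
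- Kapouleas and McGrath [KM] obtained $|\mathcal S_g|\ge cg^2$. To my knowledge this is the best previous bound.

We prove an exponential bound, and we do so within Ketover's area range. Let $\Gamma\cong\mathbb Z_2\times\mathbb Z_2$ be generated by the half-turns
$$\iota_2=\operatorname{diag}(1,-1,1,-1),\qquad \iota_3=\operatorname{diag}(1,1,-1,-1).$$

**Theorem 1.** *There is $g_0$ such that for every $g\ge g_0$,*
$$|\mathcal S_g|\ \ge\ 2^{\,g/6-3}.$$
*More precisely, there are this many pairwise non-congruent surfaces whose symmetry group in $O(4)$ is exactly $\Gamma$ and whose area is $12\pi+o(1)$ as $g\to\infty$. In particular, their areas are less than $4\pi^2$.*

We join three copies of a great sphere by $m$ small Costa surfaces along the equator. At each pole we add a Costa–Hoffman–Meeks surface of genus $k\in\{1,2,3\}$. The result has genus $3m+2k+2$, so every large genus occurs.

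A Costa surface can be placed on the equator in two ways, which are mirror images of each other. The two have the same leading asymptotics, so the balancing equations do not distinguish them to leading order. We can therefore choose between them independently at each $\Gamma$-orbit of equatorial necks.

The arrangement of the necks, and the use of singular solutions of the Jacobi equation, come from Kapouleas's doubling of the great sphere by catenoids [Ka]. An interaction energy like ours appears in Chu–Stern [CS]. Wiygul [Wi] stacked several Clifford tori using catenoids. Hauswirth and Pacard [HP] used Costa–Hoffman–Meeks surfaces as gluing blocks. Chen and Traizet [CT] made independent discrete choices in a gluing construction in $\mathbb R^3$. Our proof uses only standard elliptic theory and the facts (C1)–(C3) below.

**Conventions.** Fix $k\in\{1,2,3\}$ and let $m$ be large. Constants and error terms are uniform in all other parameters, and $o(1)$ refers to $m\to\infty$. We write $X=\tilde O(Y)$ if $|X|\le Cm^CY$ for a constant $C$. Fix a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

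## 2. The necks

Write points of $\mathbb R^3$ as $(y,z)\in\mathbb R^2\times\mathbb R$. Put $r=|y|$ and $\iota(y_1,y_2,z)=(y_1,-y_2,-z)$. Suitably placed and scaled, the Costa–Hoffman–Meeks surface $\Sigma(k)$ has the following properties.

**(C1)** [Co, HM1, HM2] It is a connected, complete, properly embedded minimal surface of genus $k$, with finite total curvature and three ends. It meets $\{z=0\}$ in $k+1$ lines through the origin at equal angles, one of which is the $y_1$-axis. It is invariant under the half-turns about these lines.

**(C2)** [HM2, Sc] For some $r_0$, its part in $\{r\le r_0\}$ is compact. Its part in $\{r\ge r_0\}$ consists of three graphs
$$z=h_e(y)=e\,(\log r+c(k))+O(1/r),\qquad e\in\{1,0,-1\},$$
and these expansions may be differentiated.

**(C3)** (Nayatani [N1, N2]; see also [Mo].) The bounded solutions of the Jacobi equation $\Delta u+|\mathrm{II}|^2u=0$ form a space of dimension four.

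We enlarge $r_0$ so that consecutive graphs differ by at least $1$. Let $\Sigma^+=\Sigma(1)$, and let $\Sigma^-$ be its reflection in $\{z=0\}$. Both satisfy (C1)–(C3), with the same constant $c(1)$.

On each of these surfaces choose the unit normal $\nu$ that points up on the top end. It then also points up on the bottom end. The half-turn $\iota$ reverses the normal, that is, $\nu\circ\iota=-\iota\nu$. Call a function *odd* if $u\circ\iota=-u$.

Translation along the $y_1$-axis and dilation give the odd Jacobi fields $T=\nu_1$ and $J=(y,z)\cdot\nu$. On the end $e$,
$$T=O(1/r),\qquad J=e\,(\log r+c(k)-1)+O(1/r). \tag{1}$$

**Lemma 2.**

(a) *Every bounded odd Jacobi field is a multiple of $T$.*

(b) *A matrix $D=\operatorname{diag}(\pm1,\pm1,\pm1)$ preserves $\Sigma^+$ and $\Sigma^-$ if $\det D=1$, and exchanges them otherwise. The surface $\Sigma^-$ is not a translate of $\Sigma^+$.*

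*Proof.* (a) The three translations and the rotation about the $z$-axis give Jacobi fields, which are bounded by (C2). They are independent, because a surface of negative Euler characteristic has no one-parameter group of conformal automorphisms. By (C3) they span the bounded Jacobi fields. The field $T$ is odd and the other three are even.

(b) The first claim follows from (C1). A translation taking $\Sigma^+$ to $\Sigma^-$ preserves the plane $\{z=0\}$, since this plane is asymptotic to the middle ends. It therefore preserves the union of the two horizontal axes, so it is trivial. If $\Sigma^+=\Sigma^-$, then $h_0\equiv0$, and $\Sigma^+$ is a plane by unique continuation. This is false. ∎

## 3. A nondegenerate balanced configuration

Let $S^2=S^3\cap\{x_4=0\}$ and $\mathcal L=\Delta_{S^2}+2$. Put
$$\Psi(v)=\tfrac v2\log(2-2v)+\tfrac{1-v}2,\qquad G(x,p)=\Psi(x\cdot p).$$
Direct computation gives $\Psi(0)=\frac12$ and $\Psi''(0)=-1$. With $r=\operatorname{dist}(x,p)$, it also gives
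$$G=\log r+O(r^2|\log r|)\ \text{ as } r\to0,\qquad \mathcal LG(\cdot,p)=2\pi\delta_p-\tfrac32\,x\cdot p. \tag{2}$$

Let $I=\mathbb Z_m\cup\{N,S\}$ and $\theta_j=2\pi j/m$. The index $j$ always lies in $\mathbb Z_m$. For $s\in\mathbb R^I$ define
$$p_j=(\cos(\theta_j+s_j),\sin(\theta_j+s_j),0),$$
$$p_N=(\sin s_N,0,\cos s_N),\qquad p_S=(\sin s_S,0,-\cos s_S).$$
Set $c_j=c(1)$ and $c_N=c_S=c(k)$. Given $\tau>0$, define for $t\in(0,\infty)^I$ and $\beta\in\mathbb R$
$$W(t,\beta,s)=\frac12\sum_{i\ne l}t_it_lG(p_i,p_l)+\frac12\sum_it_i^2\Big(\log(\tau t_i)-c_i-\frac12\Big)+\beta\sum_it_i\,x_1(p_i).$$

The neck sizes will be $\tau_i=\tau t_i$. The height of the top sheet will be
$$\varphi=\sum_i\tau_iG(\cdot,p_i)+\tau\beta x_1 .$$
With $\varphi_i=\varphi-\tau_iG(\cdot,p_i)$ and $E_i=dp_i/ds_i$, we have
$$\tau\,\partial_{t_i}W=\varphi_i(p_i)+\tau_i(\log\tau_i-c_i),\qquad \tau^2\partial_{s_i}W=\tau_i\,d\varphi_i(E_i). \tag{3}$$

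We work in the subspaces
$$X=\{(t,\beta):t_{-j}=t_j,\ t_N=t_S\},\qquad V=\{s:s_{-j}=-s_j,\ s_N=s_S\}.$$
By symmetry, the gradient of $W$ at a point of $X\oplus V$ lies in $X\oplus V$.

### The critical point

Write $\gamma(\theta)=\Psi(\cos\theta)=\ell(\theta)+\omega(\theta)$, where
$$\ell=\log|2\sin(\theta/2)|=-\sum_{n\ge1}\frac{\cos n\theta}n,\qquad \omega=(1-\cos\theta)(\tfrac12-\ell).$$
Then
$$\gamma=-\sum_{n\ge1}\gamma_n\cos n\theta,\qquad \gamma_1=\frac34,\qquad \gamma_n=\frac n{n^2-1}\quad(n\ge2).$$
For a continuous function $f$ on the circle, $\sum_jf(\theta_j)$ differs from $m$ times the mean of $f$ by at most the total variation of $f$. Since $\omega$ has mean zero and $\prod_{j\ne0}|2\sin(\theta_j/2)|=m$, we get
$$\Lambda:=\sum_{j\ne0}\gamma(\theta_j)=\log m+O(1).$$

Consider the point $(t^0,0,0)$ with $t^0_j=1$ and $t_N^0=t_S^0=\kappa$. There $\partial_\beta W$ and $\partial_sW$ vanish by dihedral symmetry. The equations $\partial_tW=0$ read
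$$\Lambda+\kappa+\log\tau-c(1)=0,\qquad \frac m{2\kappa}+\Psi(-1)+\log(\kappa\tau)-c(k)=0. \tag{4}$$
Eliminating $\tau$ gives
$$\kappa-\log\kappa-\frac m{2\kappa}=\Psi(-1)+c(1)-c(k)-\Lambda.$$
By the intermediate value theorem, (4) has a solution with
$$\kappa=\sqrt{m/2}+O(\log m),\qquad \log\tau=-\kappa+O(\log m).$$

Fix this solution and put $\varepsilon=\tau^{1/4}$. Then $\log\tau=\tilde O(1)$, and $\tilde O(\tau^a)=o(1)$ for every $a>0$. Losses that are polynomial in $m$ will therefore be harmless.

Write the Hessian of $W|_{X\oplus V}$ at this critical point in block form as $\begin{pmatrix}\mathsf A&\mathsf B\\ \mathsf B^T&\mathsf C\end{pmatrix}$.

**Lemma 3.** *This Hessian and its block $\mathsf A$ are invertible, with inverses of norm $\tilde O(1)$.*

*Proof.* For $1\le n\le m/2$ put $\mu_n=m\gamma_n/2$. We first show that
$$\begin{aligned}
P_n&:=\sum_{j\ne0}\gamma(\theta_j)(\cos n\theta_j-1)=-\mu_n+O(1),\\
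P_n'&:=\sum_{j\ne0}\gamma'(\theta_j)\sin n\theta_j=n\mu_n+O(n),\\
P_n''&:=\sum_{j\ne0}\gamma''(\theta_j)(1-\cos n\theta_j)=-n^2\mu_n+\tfrac12n^2+O(n).
\end{aligned} \tag{5}$$
Summing the Fourier series of the $C^1$ function $\gamma(\theta)(\cos n\theta-1)$ over the points $\theta_j$ gives
$$P_n=-\mu_n-\frac m2\sum_{q\ge1}(\gamma_{qm+n}+\gamma_{qm-n}-2\gamma_{qm}).$$
The $q$-th summand is $O(m^{-1}q^{-3})$, which proves the first line.

For the other two lines, the contributions of $\ell$ are the classical sums
$$\sum_{j\ne0}\tfrac12\cot(\theta_j/2)\sin n\theta_j=\frac{m-2n}2,\qquad -\sum_{j\ne0}\frac{1-\cos n\theta_j}{4\sin^2(\theta_j/2)}=-\frac{n(m-n)}2 .$$
On $[-\pi,\pi]$ we have $\omega''\in L^1$ and $|\omega'''|\le C/|\theta|$. So $\omega'\sin n\theta$ and $\omega''(1-\cos n\theta)$ have total variation $O(n)$. Their means are $\frac n2(\gamma_n-\frac1n)$ and $-\frac{n^2}2(\gamma_n-\frac1n)$. This proves (5).

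Let $Q$ be the second derivative of $W$ in the direction
$$\dot t_j=a_j,\quad \dot t_N=\dot t_S=\alpha,\quad \dot\beta=b,\quad \dot s_j=v_j,\quad \dot s_N=\dot s_S=\xi.$$
Put $Y=\sum_j(a_j\cos\theta_j-v_j\sin\theta_j)$. Using (4), we find
$$\begin{aligned}
Q={}&\sum_{j\ne l\in\mathbb Z_m}\big[a_ja_l\,\gamma-2a_jv_l\,\gamma'+v_j(v_j-v_l)\,\gamma''\big]+(1-\kappa-\Lambda)\sum_ja_j^2\\
&+2\alpha\sum_ja_j+\Big(2-\frac m\kappa\Big)\alpha^2\\
&+4\kappa\Psi'(0)\,\xi Y+\big(4\kappa^2\Psi'(-1)-\kappa m\big)\xi^2+2b\,(Y+2\kappa\xi),
\end{aligned} \tag{6}$$
where $\gamma,\gamma',\gamma''$ are evaluated at $\theta_j-\theta_l$.

The form $Q$ splits into blocks indexed by $0\le n\le m/2$. In block $n$ we have $a_j=A\cos n\theta_j$ and $v_j=\frac Bn\sin n\theta_j$, with $B$ absent if $n=0$ or $n=m/2$. The variable $\alpha$ belongs to block $0$, and $\xi,b$ belong to block $1$. Each block has size at most four and entries $\tilde O(1)$. It therefore suffices to bound the determinants away from zero.

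*Block $0$.* Here $Q=m(1-\kappa)A^2+2mA\alpha+(2-m/\kappa)\alpha^2$. The determinant is $-m(2\kappa+m/\kappa-2)$.

*Blocks $n\ge2$.* For $1\le n<m/2$, (5) gives
$$\mu_n':=-P_n''/n^2=\mu_n-\tfrac12+O(1/n)\ge\tfrac14.$$
The first line of (6) equals
$$\frac m2\Big[(P_n+1-\kappa)A^2+\frac{2P_n'}nAB+\frac{P_n''}{n^2}B^2\Big]=-\frac m2\Big[\mu_n'(A-B)^2+\kappa A^2+O(A^2+|AB|)\Big].$$
Since $|AB|\le A^2+|A||A-B|$ and $\kappa\to\infty$, this is at most $-(A^2+B^2)$ for large $m$. That settles the blocks $2\le n<m/2$. For $n=m/2$ we have $Q=m(P_n+1-\kappa)A^2\le-A^2$.

*Block $1$.* Here $Y=\frac m2(A-B)$ and $Q=q(A,B,\xi)+2b\,l(A,B,\xi)$, where $l=Y+2\kappa\xi$. On $\ker l$, the third line of (6) equals $(-\kappa m+O(\kappa^2))\xi^2$. Hence $q\le-(A^2+B^2+\xi^2)$ on $\ker l$. The determinant of the block is $-|l|^2\det(q|_{\ker l})$, which is bounded away from zero.

For $\mathsf A$ we set $B=\xi=0$. Block $0$ is unchanged, block $1$ has determinant $-m^2/4$, and the other blocks satisfy $Q\le -A^2$. ∎

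From now on $s\in V$ is a parameter with $|s|\le\varepsilon$, and
$$(t,\beta)=(t^0,0)-\mathsf A^{-1}\mathsf Bs.$$
Put $\mathsf K=\mathsf C-\mathsf B^T\mathsf A^{-1}\mathsf B$. Its inverse is a block of the inverse Hessian, so $\|\mathsf K^{-1}\|=\tilde O(1)$. The third derivatives of $W$ are $\tilde O(1)$ within distance $1/m$ of the critical point. Therefore
$$\nabla_{(t,\beta)}W=\tilde O(\varepsilon^2),\qquad \nabla_sW=\mathsf Ks+\tilde O(\varepsilon^2). \tag{7}$$

Let $d$ be the distance on $S^2$ to the set $\{p_i\}$. Near $p_i$ we write $r$ for the distance to $p_i$. The discs $\{r\le2/m\}$ are disjoint. On the $i$-th disc, $\varphi_i$ and each of its derivatives are $\tilde O(\tau)$.

The $x_2$ and $x_3$ components of $\sum\tau_ip_i$ vanish by symmetry, and its $x_1$ component is $\tau\partial_\beta W$. So (2), (3) and (7) give
$$\mathcal L\varphi=-\tfrac32\,x\cdot\sum_i\tau_ip_i=\tilde O(\tau^{3/2})\quad\text{on }\{d>0\}, \tag{8}$$
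$$\varphi=\tau_i\big(\log(r/\tau_i)+c_i\big)+\tilde O(\tau^{3/2})\quad\text{on }\{\varepsilon^2\le r\le2\varepsilon^2\}. \tag{9}$$
In (9), the $l$-th derivatives of the error are $\tilde O(\tau^{3/2}r^{-l})$.

**Lemma 4.** *We have $\varphi\ge\tau$ on $\{d\ge\varepsilon^2\}$.*

*Proof.* First let $s=0$. On the circles $r=\varepsilon^2$, (9) gives $\varphi\ge2\tau$. At a point of the equator with angle $\theta$ and $d\ge\varepsilon^2$,
$$\varphi/\tau=\kappa+\log|2\sin(m\theta/2)|+O(1)\ge\kappa/2-O(\log m)\ge2.$$
The first Dirichlet eigenvalue of a hemisphere is $2$. Hence $\mathcal L$ satisfies the maximum principle on the smaller domains $\{\pm x_3>0,\ d>\varepsilon^2\}$. There $\mathcal L(\varphi-2\tau)=-4\tau<0$, so $\varphi\ge2\tau$.

For general $s$, compare with $s=0$. Use the same normal coordinates about $p_i$ where $r\le1/m$, and the same point of $S^2$ elsewhere. The function $\varphi$ changes by $\tilde O(\tau\varepsilon)$. ∎

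## 4. Approximate solutions

Use the coordinates $(x,z)\mapsto(x\cos z,\sin z)$ near $S^2$. The metric is $\cos^2z\,g_{S^2}+dz^2$.

Near $p_i$, let $y$ be normal coordinates on $S^2$ for the frame $(E_i,E_i')$, where $E_j'=(0,0,1)$ and $E_N'=-E_S'=(0,1,0)$. We call $(y,z)$ *chart $i$*. In it the metric is Euclidean up to a smooth error $O(|y|^2+z^2)$. The group $\Gamma$ acts as follows.

- The map $\iota_3$ preserves each chart $j$ and exchanges charts $N$ and $S$. In both cases it is given by $\iota$.
- The map $\iota_2$ acts as $\iota$ in charts $N$ and $S$. It takes chart $j$ to chart $-j$ by the half-turn about the $y_2$-axis.

Fix a sequence of signs $\sigma\in\{\pm1\}^{\mathbb Z_m}$ that is *even*, meaning $\sigma_{-j}=\sigma_j$. Put $\Sigma_j=\Sigma^{\sigma_j}$ and $\Sigma_N=\Sigma_S=\Sigma(k)$. Define $M=M(\sigma,s)$ in three pieces.

- Over $\{r\le\varepsilon^2\}$ in chart $i$, it is $\tau_i\Sigma_i$.
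- Over $\{d\ge2\varepsilon^2\}$, it consists of the three graphs $z=\psi_e:=e\varphi$, for $e\in\{1,0,-1\}$.
- Over $\{\varepsilon^2\le r\le2\varepsilon^2\}$, it consists of the graphs of
$$\psi_e=\chi(r/\varepsilon^2)\,\tau_ih_e(y/\tau_i)+\big(1-\chi(r/\varepsilon^2)\big)e\varphi,$$
where the $h_e$ are the ends of $\Sigma_i$.

Outside the cores $\{r\le r_0\tau_i\}$, the surface consists of three graphs, which we still denote by $\psi_e$. By (C2), (9) and Lemma 4, consecutive graphs differ by at least $\tau/2$. So $M$ is a smooth, closed, connected, embedded, $\Gamma$-invariant surface. Its Euler characteristic is
$$3\big(2-(m+2)\big)-3m-2(2k+1),$$
so its genus is $3m+2k+2$.

Let $\nu$ be the unit normal of $M$ that points up on the top sheet. Both $\iota_2$ and $\iota_3$ reverse it. Call a function $u$ on $M$ *equivariant* if $u\circ\iota_2=u\circ\iota_3=-u$. Normal graphs of equivariant functions are $\Gamma$-invariant.

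Define a weight by
$$\rho=\chi(mr)\sqrt{r^2+\tau_i^2}+\big(1-\chi(mr)\big)/m\quad\text{on }\{r\le2/m\},$$
and $\rho=1/m$ elsewhere. Then $\rho\ge\tau/2$, and
$$|\nabla^l\psi_e|=\tilde O(\tau\rho^{-l}). \tag{10}$$
Let $\|\cdot\|_l$ denote the $C^{l,1/2}$ norm for the metric $\rho^{-2}g_M$.

Given $q\in M$, multiply lengths by $\rho(q)^{-1}$. Consider an intrinsic ball of fixed radius about $q$ in the rescaled surface. On it, the second fundamental form and $\log(\rho/\rho(q))$ are uniformly bounded, together with their derivatives. This follows from (C2) where $r\le\varepsilon^2$, and from (10) elsewhere. In particular, Schauder estimates in these norms hold with uniform constants.

The normal exponential map of $M$ is injective on vectors of length at most $c\tau$, for a uniform $c>0$. Indeed, the cores are dilates by $\tau_i\geq\tau/2$ of fixed compact embedded surfaces. The rest of $M$ consists of graphs with bounded slope, curvature $O(1/\tau)$ and separation at least $\tau/2$.

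Let $\mathcal H(u)$ be $\rho^2$ times the mean curvature of the normal graph of $u$. It is equivariant when $u$ is. Write
$$\mathcal H(u)=\mathcal H(0)+Lu+\mathcal R(u),\qquad L=\rho^2\big(\Delta_M+|\mathrm{II}|^2+2\big).$$
After the rescaling above, mean curvature is a uniformly smooth function of the $2$-jet of $u/\rho(q)$. So for $\|u\|_2,\|v\|_2\le c\tau$,
$$\|\mathcal R(u)-\mathcal R(v)\|_0\le C\tau^{-1}\big(\|u\|_2+\|v\|_2\big)\|u-v\|_2. \tag{11}$$

**Lemma 5.** $\|\mathcal H(0)\|_0=\tilde O(\tau^{3/2})$.

*Proof.* On $\{r\le\varepsilon^2\}$ the surface is minimal for the Euclidean metric of the chart. After rescaling by $\rho(q)^{-1}$, the two ambient metrics differ near $q$ by $O(\rho^2)$, together with their derivatives. Hence $\mathcal H(0)=O(\rho^3)=O(\tau^{3/2})$ there, with derivatives.

On $\{d\ge\varepsilon^2\}$, expand the mean curvature of a graph over $S^2$ and use (10). This gives
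$$\mathcal H(0)=\pm\rho^2\mathcal L\psi_e+\tilde O(\tau^2/\rho).$$
By (C2) and (9), $|\nabla^l(\psi_e-e\varphi)|=\tilde O(\tau^{3/2}\rho^{-l})$. The claim now follows from (8). ∎

## 5. The linear estimate

We transfer $T$ and $J$ from $\Sigma_i$ to $\tau_i\Sigma_i$ by composing with the dilation. Using the Euclidean geometry of $\tau_i\Sigma_i$, put
$$L_i=(r^2+\tau_i^2)(\Delta+|\mathrm{II}|^2),\qquad d\hat A=\frac{dA}{r^2+\tau_i^2},\qquad Z_i=\chi(r/\tau_i)\,T.$$
These objects are scale invariant. We regard $Z_i$ as a function on $M$. If $\lambda\in V$, then $\sum\lambda_iZ_i$ is equivariant. If $u$ is equivariant, then $(\int uZ_i\,d\hat A)_{i\in I}\in V$.

**Proposition 6.** *For every equivariant $f\in C^{0,1/2}(M)$, there are a unique equivariant $u\in C^{2,1/2}(M)$ and a unique $\lambda\in V$ such that*
$$Lu=f+\sum_i\lambda_iZ_i,\qquad \int uZ_i\,d\hat A=0\quad(i\in I). \tag{12}$$
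*Moreover, $\|u\|_2+|\lambda|=\tilde O(\|f\|_0)$.*

*Proof.* The map
$$(u,\lambda)\mapsto\Big(Lu-\sum\lambda_iZ_i,\ \big(\textstyle\int uZ_i\,d\hat A\big)_i\Big)$$
is Fredholm of index zero on the equivariant spaces. It therefore suffices to prove the estimate for solutions of (12). Put
$$U=\|u\|_2,\qquad \eta=\|f\|_0+\varepsilon U.$$
We will show that $\sup|u|+|\lambda|=\tilde O(\eta)$.

**Step 1: the necks.** Fix $i$. The function $v=\chi(2r/\varepsilon^2)u$ is odd and compactly supported on $\tau_i\Sigma_i$. On its support $(L-L_i)u=O(\varepsilon^4U)$, by the comparison of metrics in Lemma 5. Hence
$$L_iv=\lambda_iZ_i+f_1+f_2.$$
Here $f_1=O(\eta)$ is supported in $\{r\le\varepsilon^2\}$. The commutator term $f_2=O(U)$ is odd and supported in $\{\varepsilon^2/2\le r\le\varepsilon^2\}$. These two sets have $\hat A$-measure $O(|\log\tau|)$ and $O(1)$ respectively.

Integrate the equation against the Jacobi field $T$. On the support of $f_2$ we have $T=\tilde O(\varepsilon^2)$. The integral $\int Z_iT\,d\hat A$ is a positive constant depending only on $\Sigma_i$. Thus
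$$\lambda_i=\tilde O(\eta).$$

Now compactify $\Sigma_i$ conformally by adding a point $q_e$ at each end. Fix a smooth $\iota$-invariant conformal metric on the compactification, with distance $\bar d$. The ends are embedded, so $\bar d(\cdot,q_e)$ is comparable to $\tau_i/r$ on the end $e$ of $\tau_i\Sigma_i$.

The Gauss map extends smoothly to the compactification. So $\bar L=\bar\Delta+|\bar\nabla\nu|^2$ has smooth coefficients, and $L_iv\,d\hat A=\bar Lv\,d\bar A$. The kernel of $\bar L$ consists of the bounded Jacobi fields. Let $\Pi$ be the orthogonal projection onto this kernel, and let $\mathcal G$ be the Green function of $\bar L$ on its complement. Then
$$v=\Pi v+\int\mathcal G(\cdot,q)\,L_iv(q)\,d\hat A(q),$$
with the standard bounds $|\mathcal G|\le C(1+|\log\bar d|)$ and $|\bar\nabla_q\mathcal G|\le C/\bar d$.

Summing over dyadic annuli gives $\int_{r\le\varepsilon^2}|\mathcal G(x,\cdot)|\,d\hat A=O(\log^2\tau)$, uniformly in $x$. Hence $\lambda_iZ_i+f_1$ contributes $\tilde O(\eta)$ to $v$.

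Suppose that $r(x)\le4\varepsilon^3$ and that $q\in\operatorname{supp}f_2$ lies on the end $e$. Then $\bar d(q,q_e)\le C\varepsilon\,\bar d(x,q_e)$, so
$$\mathcal G(x,q)=\mathcal G(x,q_e)+O(\varepsilon).$$
Since $f_2$ is odd, its integral over the end $e$ equals $-2\pi e\,a_i$ for some number $a_i=O(U)$. By (1), $\bar LJ=-2\pi(\delta_{q_1}-\delta_{q_{-1}})$, and therefore
$$J-\Pi J=-2\pi\big(\mathcal G(\cdot,q_1)-\mathcal G(\cdot,q_{-1})\big).$$
So $f_2$ contributes $a_i(J-\Pi J)+O(\varepsilon U)$ to $v(x)$.

By Lemma 2(a), $\Pi v$ and $\Pi J$ are multiples of $T$. We conclude that
$$u=a_iJ+a_i'T+\tilde O(\eta)\ \text{ on }\{r\le4\varepsilon^3\},\qquad |a_i'|\le C|a_i|+\tilde O(\eta). \tag{13}$$
The bound on $a_i'$ comes from the condition $\int uZ_i\,d\hat A=0$.

Each of $\iota_2,\iota_3$ exchanges top and bottom ends and changes the sign of $u$. Hence $a_{-j}=a_j$ and $a_N=a_S$.

**Step 2: the sheets.** Let $u_e$ be the restriction of $u$ to the sheet $e$, viewed as a function on $\{d\ge\varepsilon^3/2\}\subset S^2$. There $\tau/\rho=O(\varepsilon)$ and all the $Z_i$ vanish. So (10) and (12) give
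$$\rho^2\mathcal Lu_e=\tilde O(\eta).$$

Put $w_i=G(\cdot,p_i)-\log\tau_i+c_i-1$. On the annulus $\{\varepsilon^3/2\le r\le4\varepsilon^3\}$, (1) and (2) give $T=\tilde O(\varepsilon)$ and $J=ew_i+\tilde O(\varepsilon)$. By (13), on this annulus
$$u_e-ea_iw_i=\tilde O(\eta),\qquad r^2\mathcal L(u_e-ea_iw_i)=\tilde O(\eta).$$
Interior estimates then give $r|\nabla(u_e-ea_iw_i)|=\tilde O(\eta)$ on $\{\varepsilon^3\le r\le2\varepsilon^3\}$.

Define $\tilde u_e$ on $S^2\setminus\{p_i\}$ by
$$\tilde u_e=\chi(r/\varepsilon^3)\,ea_iw_i+\big(1-\chi(r/\varepsilon^3)\big)u_e$$
near each $p_i$, and by $\tilde u_e=u_e$ elsewhere. As distributions,
$$\mathcal L\tilde u_e=2\pi e\sum_ia_i\delta_{p_i}+\tilde O\big(\eta\,(d+\varepsilon^3)^{-2}\big). \tag{14}$$

By (2), $\frac1{2\pi}\int G(\cdot,q)\,\mathcal L\tilde u_e(q)\,dq$ equals $\tilde u_e$ minus its $L^2$ projection onto the linear functions. The reflections in $x_2$ and in $x_3$ each take $\tilde u_e$ to $-\tilde u_{-e}$. So this projection equals $e\,b\,x_1$ for some $b$ independent of $e$. Also $\int|G(x,\cdot)|(d+\varepsilon^3)^{-2}=\tilde O(1)$, uniformly in $x$. Therefore
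$$\tilde u_e=e\Big(\sum_ia_iG(\cdot,p_i)+bx_1\Big)+\tilde O(\eta). \tag{15}$$

Take $e=1$. Let $x\to p_i$ in (15), and pair (14) with $x_1$. This gives
$$\sum_{l\ne i}a_lG(p_i,p_l)+a_i(\log\tau_i-c_i+1)+b\,x_1(p_i)=\tilde O(\eta),$$
$$\sum_ia_i\,x_1(p_i)=\tilde O(\eta).$$
The left sides are the Hessian of $W$ in the variables $(t,\beta)$, applied to $(a,b)\in X$. At the present parameters this Hessian is $\mathsf A+\tilde O(\varepsilon)$. By Lemma 3, $|a|+|b|=\tilde O(\eta)$.

Now (13) and (15) give $\sup|u|=\tilde O(\eta)$. Schauder estimates give $U=\tilde O(\|f\|_0+\varepsilon U)$. Since $\tilde O(\varepsilon)=o(1)$, the last term can be absorbed. ∎

## 6. Exact solutions

**Proposition 7.** *For $m$ large and every even $\sigma$, there are $s\in V$ with $|s|\le\varepsilon$ and an equivariant function $u$ on $M(\sigma,s)$ with $\|u\|_2=\tilde O(\tau^{3/2})$ whose normal graph $M_\sigma$ is an embedded minimal surface.*

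*Proof.* **Step 1: solving up to the $Z_i$.** Fix $s$. Given an equivariant $v$ with $\|v\|_2\le\tau^{5/4}$, solve (12) with $f=-\mathcal H(0)-\mathcal R(v)$. By Lemma 5, (11) and Proposition 6, the solution satisfies $\|u\|_2=\tilde O(\tau^{3/2})$. The map $v\mapsto u$ has Lipschitz constant $\tilde O(\tau^{1/4})$, so it is a contraction. Its unique fixed point satisfies
$$\mathcal H(u)=\sum_i\lambda_iZ_i,\qquad \|u\|_2=\tilde O(\tau^{3/2}). \tag{16}$$
Since $\|u\|_2=o(\tau)$, the graph of $u$ is embedded.

The surfaces $M(\sigma,s)$ form a smooth family, which we identify by $\Gamma$-equivariant diffeomorphisms. The fixed point lies in the interior of the ball, and the linearized problem there is invertible by (11) and Proposition 6. By the implicit function theorem and uniqueness, $(u,\lambda)$ depends continuously on $s$.

**Step 2: the fluxes.** Let $K_i$ be the infinitesimal rotation in the plane spanned by $p_i$ and $E_i$, normalized by $K_i(p_i)=E_i$. In the coordinates $(x,z)$ it is a Killing field of $S^2$ that does not depend on $z$.

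Let $D_i$ be the part of the graph of $u$ over the disc $\{r\le1/m\}$ about $p_i$. Let $\mathcal F_i(s)$ be the integral over $\partial D_i$ of the inner product of $K_i$ with the outward conormal. By symmetry, $\mathcal F(s)\in V$. The first variation formula and (16) give
$$\mathcal F_i=\int_{D_i}\langle\vec H,K_i\rangle=\lambda_i\Big(\int Z_iT\,d\hat A+o(1)\Big).$$
So it suffices to find $s$ with $\mathcal F(s)=0$.

We compute $\mathcal F_i$ on the boundary. Write $K=K_i$, and let $n$ be the outward unit normal in $S^2$ to the circles about $p_i$. A graph $z=w$ contributes
$$\int_{r=1/m}\cos w\,\sqrt{\cos^2w+|\nabla w|^2}\,\Big(K\cdot n-\frac{(Kw)\,\partial_nw}{\cos^2w+|\nabla w|^2}\Big).$$
Since $\int K\cdot n=0$, this equals $\int_{r=1/m}\Theta(w)\cdot n+O(\|w\|_{C^1}^4)$, where
$$\Theta(w)=\big(\tfrac12|\nabla w|^2-w^2\big)K-(Kw)\nabla w .$$
Near $\partial D_i$, the three sheets are graphs of functions $e\varphi+\tilde O(\tau^{3/2})$, and $\varphi=\tilde O(\tau)$. Both estimates hold in $C^1$. Hence
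$$\mathcal F_i=2\int_{r=1/m}\Theta(\varphi)\cdot n+\tilde O(\tau^{5/2}).$$

Since $K$ is Killing, $\operatorname{div}\Theta(\varphi)=-(K\varphi)\mathcal L\varphi$. By (8), its integral over the punctured disc is $\tilde O(\tau^{5/2})$. As $r\to0$ we have $\nabla\varphi=\tau_in/r+\nabla\varphi_i+O(r|\log r|)$, so
$$\Theta(\varphi)\cdot n=-\frac{\tau_i^2}{2r^2}\,K\cdot n-\frac{\tau_i}r\,K\varphi_i+O(\log^2r).$$
The first term integrates to zero over each circle. The integrals over small circles therefore tend to $-2\pi\tau_i\,d\varphi_i(E_i)$. With (3) and (7), we obtain
$$\mathcal F(s)=-4\pi\tau^2\big(\mathsf Ks+\tilde O(\varepsilon^2)\big).$$

The continuous map
$$s\mapsto s+(4\pi\tau^2)^{-1}\mathsf K^{-1}\mathcal F(s)$$
thus has size $\tilde O(\varepsilon^2)$, and so sends the ball $\{s\in V:|s|\le\varepsilon\}$ into itself. Brouwer's theorem gives a fixed point. There $\mathcal F=0$, hence $\lambda=0$, and the graph of $u$ is minimal. It is smooth by elliptic regularity. ∎

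Each $M_\sigma$ is $\Gamma$-invariant and has genus $3m+2k+2$. Since $\|u\|_2=o(\tau)$, the following hold as $m\to\infty$, uniformly in $\sigma$ and $j$.

**(P1)** The surface $M_\sigma$ tends to $S^2$ in Hausdorff distance, and its area tends to $12\pi$. Indeed, the part of $M$ over $\{d\le\varepsilon^2\}$ has area $O(m\varepsilon^4)$, and the rest consists of three graphs of $C^1$ norm $o(1)$.

**(P2)** In chart $j$, the surface $\tau^{-1}M_\sigma$ is $o(1)$-close to $\Sigma^{\sigma_j}$ in $C^2$ on each compact set.

**(P3)** For each $c>0$ there is $C$ such that, for large $m$, every point of $M_\sigma$ with $|\mathrm{II}|\ge c/\tau$ lies within $C\tau$ of an equatorial point $p_j$. Indeed, $|\mathrm{II}|=O(1/\rho)$, and $\rho\ge\kappa\tau/2$ on the polar necks, with $\kappa\to\infty$.

## 7. Counting

**Lemma 8.** *Let $m$ be large, and let $\Phi\in O(4)$ satisfy $\Phi(M_\sigma)=M_{\sigma'}$. Then there is $l\in\mathbb Z_m$ such that*
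$$\sigma'_{j+l}=(\det\Phi)\,\sigma_j\quad\text{for all }j.$$
*If this $l$ is $0$ and $\det\Phi=1$, then $\Phi$ is within $o(1)$ of an element of $\Gamma$.*

*Proof.* Let $p_j'$ be the equatorial neck points of $M_{\sigma'}$. By (P2) and (P3), $\Phi(p_j)$ lies within $C\tau$ of some $p'_{\pi(j)}$.

The points $p_j$ and $p_j'$ lie within $\varepsilon$ of the vertices of the same regular $m$-gon, and $\varepsilon=o(1/m)$. So $\pi$ is injective and takes neighbours to neighbours. Thus $\pi(j)=l\pm j$, with $l$ and the sign independent of $j$.

By (P1), $\Phi$ preserves the $x_4$-axis up to $o(1)$. Hence $\Phi=\Phi_0+o(1)$, where $\Phi_0$ acts on the $x_1x_2$-plane by the symmetry $\pi$ of the polygon, and on $x_3$ and $x_4$ by signs. If $l=0$ and $\det\Phi=1$, then $\Phi_0\in\Gamma$.

Express $\Phi$ in charts $j$ and $\pi(j)$, both dilated by $\tau^{-1}$. On compact sets it is $o(1)$-close to a diagonal sign matrix $D$ followed by a bounded translation, and $\det D=\det\Phi$.

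Suppose that $\sigma'_{\pi(j)}\ne(\det\Phi)\sigma_j$ for a sequence of examples with $m\to\infty$. Passing to a subsequential limit in (P2), we find that $\Sigma^-$ is a translate of $\Sigma^+$. This contradicts Lemma 2(b). So $\sigma'_{l\pm j}=(\det\Phi)\sigma_j$ for all $j$ once $m$ is large. Since $\sigma$ is even, the claim follows. ∎

*Proof of Theorem 1.* Given a large $g$, choose $k\in\{1,2,3\}$ and $m$ with $g=3m+2k+2$. Then $m\ge(g-8)/3$.

There are $2^{\lfloor m/2\rfloor+1}$ even sequences. Call one *generic* if none of its nontrivial cyclic shifts equals $\sigma$ or $-\sigma$.

If $\sigma$ is not generic, then its shift by some proper divisor $l$ of $m$ equals $\pm\sigma$. The sequence is then determined by $l$, this sign, and $\sigma_0,\dots,\sigma_{\lfloor l/2\rfloor}$. So at most $m\,2^{m/4+2}$ even sequences are not generic.

Let $\sigma$ be generic, and suppose that $M_{\sigma'}$ is congruent to $M_\sigma$. By Lemma 8, $\sigma'$ is the shift of $\pm\sigma$ by some $l$. Both sequences are even, so $2l$ is a period of $\sigma$. Hence $2l=0$ in $\mathbb Z_m$, which leaves at most four possibilities for $\sigma'$.

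The generic sequences therefore give at least
$$(1-o(1))\,2^{\lfloor m/2\rfloor-1}\ \ge\ (1-o(1))\,2^{(g-17)/6}\ \ge\ 2^{\,g/6-3}$$
congruence classes. By (P1), their areas are $12\pi+o(1)<4\pi^2$.

Finally, let $\Phi$ be a symmetry of $M_\sigma$ with $\sigma$ generic. Lemma 8 forces $l=0$ and $\det\Phi=1$, so $\Phi$ is within $o(1)$ of $\Gamma$. The symmetries near the identity therefore form a subgroup contained in an $o(1)$-neighbourhood of the identity. This subgroup is trivial, because $O(4)$ has no small subgroups. Since $M_\sigma$ is $\Gamma$-invariant, its symmetry group is exactly $\Gamma$. ∎
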